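\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bO}{\mathbb{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{H\"older Rigidity of Quaternionic and Octonionic Heisenberg Groups}
\author{Claude}
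\date{Autonomous unpublished manuscript}

\begin{abstract}
For the quaternionic and octonionic Heisenberg groups with their Carnot--Carath\'eodory metrics, we prove that an injective map of a domain into the group is M\"obius as soon as its H\"older exponent exceeds an explicit constant smaller than $1$. The proof also shows that every sublinear bilipschitz equivalence of a quaternionic hyperbolic space or of the Cayley plane is at sublinear distance from an isometry, and it improves the upper bounds in Gromov's H\"older equivalence problem for these groups.
\end{abstract}

\maketitle

\section{Introduction}

The ideal boundary of a rank one symmetric space is the one point compactification of a nilpotent group $G$ with a Carnot--Carath\'eodory metric, and the isometries of the space act on it by \emph{M\"obius transformations}. For the quaternionic hyperbolic space of real dimension $4r+4$, $r\geq1$, and for the Cayley plane, the groups are
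$$G_r=\bH^r\oplus\operatorname{Im}\bH,\qquad G_\bO=\bO\oplus\operatorname{Im}\bO.$$
Pansu \cite{Pansu} proved that every quasiconformal homeomorphism of these boundaries is M\"obius, and deduced that every quasi-isometry of these spaces is at bounded distance from an isometry. Local versions, and extensions to Sobolev maps and to other groups, can be found in \cite{CC,CO,KMX}. These results rely on Pansu's theorem that the maps in question are differentiable almost everywhere.

A H\"older map, however, need not be differentiable anywhere. Gromov \cite{Gromov} raised the general problem of deciding which H\"older homeomorphisms exist between Carnot--Carath\'eodory spaces; see also \cite{PansuHolder,WY}. As far as we know, it has remained open whether Pansu's rigidity theorem holds for any H\"older exponent below $1$. The same difficulty appears at large scale for the sublinear bilipschitz equivalences of Cornulier \cite{Cornulier}. Pallier \cite{Pallier} showed that these maps distinguish the rank one symmetric spaces, but we know of no extension of Pansu's theorem to them.

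Our main theorem shows that the rigidity does persist below Lipschitz regularity.

\begin{theorem}\label{thm:main}
Let $G=G_r$ and $w=2r+6$, or let $G=G_\bO$ and $w=16$. Let $U\subseteq G$ be connected and open, and let $f:U\to G$ be continuous and injective. Suppose that, for some
$$\frac{w}{w+1}<\alpha\leq1,$$
the map $f$ is locally $\alpha$-H\"older for the Carnot--Carath\'eodory metric, or more generally $\alpha$-H\"older in $L^{w+1}$. Then $f$ is the restriction of a M\"obius transformation.
\end{theorem}

\begin{remark}
Nothing is assumed about the regularity of $f^{-1}$. Some lower bound on $\alpha$ is needed, since every smooth diffeomorphism is locally $\frac12$-H\"older. We do not claim that $w/(w+1)$ is the optimal threshold.
\end{remark}

The averaged form of the hypothesis has the following consequence.

\begin{corollary}\label{cor:sbe}
Let $X$ be a quaternionic hyperbolic space of real dimension at least $8$ or the Cayley plane, with base point $o$. For every sublinear bilipschitz equivalence $F:X\to X$ there is an isometry $g$ such that $d(F(x),g(x))/d(o,x)\to0$ as $x\to\infty$.
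\end{corollary}

One step of the proof also gives a new obstruction in Gromov's H\"older equivalence problem, which asks for the largest H\"older exponent of a local homeomorphism from Euclidean space to $G$.

\begin{theorem}\label{thm:exponent}
Let $G$ be a Carnot group of step two and dimension $n$, with Lie algebra $V\oplus Z$. Let $\fh_V\subseteq V\otimes\bC$ and $\fh_Z\subseteq Z\otimes\bC$ be complex subspaces of codimensions $i$ and $j$, not both zero, with $[\fh_V,\fh_V]\subseteq\fh_Z$. If a nonempty open subset of $\bR^n$ admits an injective $\alpha$-H\"older map to $G$, then
$$\alpha\leq\frac{i+j}{i+2j}.$$
In particular, $\alpha\leq\frac{2r+3}{2r+6}$ for $G=G_r$, and $\alpha\leq\frac58$ for $G=G_\bO$.
\end{theorem}

\begin{remark}
Gromov's criteria \cite{Gromov,PansuHolder} use real horizontal submanifolds, or the least weight occurring in a Lie algebra cohomology group. They give $\frac{r+1}{r+2}$ for $G_r$ and $\frac{13}{20}$ for $G_\bO$, and we know of no better earlier bounds. Our gain comes from subalgebras which are not defined over $\bR$. We do not determine the optimal exponents.
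\end{remark}

Here are the definitions used in the statements.

\begin{definition}
For a continuous map $f$ from an open subset $U$ of a Carnot group to a metric space, put $\osc_\epsilon f(x)=\sup\{d(f(x),f(y))\mid d(x,y)\leq\epsilon\}$. We call $f$ \emph{$\alpha$-H\"older in $L^p$} if $\|\osc_\epsilon f\|_{L^p(K)}=O(\epsilon^\alpha)$ as $\epsilon\to0$, for every compact $K\subset U$.
\end{definition}

\begin{definition}\label{def:sbe}
Write $|x|=d(o,x)$. A map $F:X\to X$ is a \emph{sublinear bilipschitz equivalence} if there are $L\geq1$ and a nondecreasing function $u(t)=o(t)$ such that, for all $x,y\in X$, we have $d(y,F(X))\leq u(|y|)$ and
$$L^{-1}d(x,y)-u(\max(|x|,|y|))\leq d(F(x),F(y))\leq L\,d(x,y)+u(\max(|x|,|y|)).$$
\end{definition}

To prove Theorem \ref{thm:main} we use a complex subalgebra to produce an immersion $\zeta:G\to\bC^q$, such that the closed forms $h(\zeta)\,d\zeta_1\wedge\dots\wedge d\zeta_q$, with $h$ holomorphic, have large weight. Their leading parts can be pulled back by $f$ as distributions. These distributions satisfy a first order system which forces them to be harmonic for the sub-Laplacian, hence smooth. Injectivity of $f$ prevents them from vanishing identically, and dividing one by another shows that $\zeta\circ f$ is smooth on an open set.

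Several ingredients have precedents. Donaldson--Sullivan \cite{DS} and Iwaniec--Martin \cite{IM} obtained regularity of conformal maps in even dimensions by pulling back forms of middle degree. Weights of forms were used by Gromov \cite{Gromov}, and our first order system is part of the Rumin complex \cite{Rumin}. Kleiner--M\"uller--Xie \cite{KMX} pull back forms by mollified Sobolev maps of Carnot groups, and estimates of the kind we need for H\"older maps occur in \cite{Zust,CDS}. The Gaussian used to prove nonvanishing comes from the approximation theorem of Baouendi--Treves \cite{BT}.

\section{Proof of the Theorems}

\subsection{Forms and complex subalgebras}
All Carnot groups below have step at most two, so Euclidean space is included. We identify $G$ with its Lie algebra $\fg=V\oplus Z$, with product $x\cdot y=x+y+\frac12[x,y]$. Left translations are then affine and the dilations $\delta_t$ are linear. Put $n=\dim G$ and $Q=\dim V+2\dim Z$. Fix an inner product with $V\perp Z$, the standard one for $G_r$ and $G_\bO$. Let $X_k$ and $T_a$ be orthonormal bases of $V$ and $Z$, viewed as left invariant vector fields, let $e^k$ and $\theta^a$ be the dual forms, and write $[X_k,X_l]=\sum_a\omega_a(X_k,X_l)T_a$.

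Forms are complex valued and are regarded as functions with values in $\Lambda^*\fg_\bC^*$. A monomial with $i$ factors $e^k$ and $j$ factors $\theta^a$ has \emph{bidegree} $(i,j)$ and \emph{weight} $i+2j$. We write $\beta^{i,j}$ for the component of $\beta$ of bidegree $(i,j)$. Then
$$d=d_0+d_H+d_Z,\qquad d_H=\sum_ke^k\wedge X_k,\qquad d_Z=\sum_a\theta^a\wedge T_a,$$
where $d_0$ is the Lie algebra differential, acting pointwise by $d_0e^k=0$ and $d_0\theta^a=-\omega_a$. The three operators have bidegrees $(2,-1)$, $(1,0)$ and $(0,1)$. Note that $d_0d_H=-d_Hd_0$, and that $d_0$ vanishes in degree $n-1$.

Let $E^{i,j}$ be the part of $\ker d_0\cap(\operatorname{im}d_0)^\perp$ of bidegree $(i,j)$. It represents the Lie algebra cohomology in that bidegree. Let $P$ be the orthogonal projection onto $\bigoplus E^{i,j}$. We will study the operator
$$D=Pd_H:\mathcal D'(U;E^{i,j})\to\mathcal D'(U;E^{i+1,j}).$$

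By a \emph{subalgebra of type $(i,j)$} we mean a complex subalgebra $\fh=\fh_V\oplus\fh_Z\subseteq\fg_\bC$ as in Theorem \ref{thm:exponent}. We then write $q=i+j$ and $w=i+2j$, and we let $\Omega_\fh$ be a generator of the top exterior power of the annihilator of $\fh$. It has bidegree $(i,j)$.

\begin{lemma}\label{lem:subalgebra}
Let $\fh$ be a subalgebra of type $(i,j)$.
\begin{enumerate}
\item We have $d_0\Omega_\fh=0$. If $\fh$ has a vector space complement which is also a graded subalgebra, then $\Omega_\fh$ is not $d_0$-exact.
\item There is a polynomial map $\zeta:G\to\bC^q$ such that $\Omega=d\zeta_1\wedge\dots\wedge d\zeta_q$ is a nowhere vanishing multiple of $\Omega_\fh$. If $\fh\cap\fg=0$, then $\zeta$ is an immersion.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\theta\in Z_\bC^*$ annihilates $\fh_Z$, then $d_0\theta$ vanishes on $\fh_V$, so it lies in the ideal generated by the annihilator of $\fh_V$ in $V_\bC^*$. Hence $d_0\Omega_\fh=0$. For a complementary subalgebra $\fh'$, the product $\Omega_\fh\wedge\Omega_{\fh'}$ is a nonzero form of top degree, which is not $d_0$-exact. This proves (1).

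Choose complements of $\fh_V$ and $\fh_Z$. Denote the components in the complements by a prime, and those in $\fh$ by a double prime. On the complexified group define
$$\zeta(x,z)=\big(x',(z-\tfrac12[x',x''])'\big),\qquad x\in V_\bC,\ z\in Z_\bC.$$
This is a holomorphic submersion, and it is invariant under right multiplication by $\exp\fh$ because $[\fh_V,\fh_V]\subseteq\fh_Z$. Thus at each point of $G$ the complex linear map $d\zeta:\fg_\bC\to\bC^q$ is onto with kernel $\fh$, which gives (2).
\end{proof}

In particular, $h(\zeta)\Omega$ is a closed form of bidegree $(i,j)$ for every entire function $h$ on $\bC^q$.

\begin{example}\label{ex:H}
For $G_r$ we have $V=\bH^r$ and $\omega_a(x,y)=\langle J_ax,y\rangle$, where $J_1,J_2,J_3$ are the left multiplications by the imaginary units. Right multiplication by an imaginary unit is a complex structure on $V$ which preserves every $\omega_a$. Let $\fh\subset V_\bC$ be one of its two eigenspaces. Every $\omega_a$ vanishes on $\fh$, so $\fh$ is a subalgebra of type $(2r,3)$, with $w=2r+6$ and $\fh\cap\fg=0$. The form $\Omega_\fh$ is not $d_0$-exact, since there are no forms with four factors $\theta^a$.
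\end{example}

\begin{example}\label{ex:O}
The group $\mathrm{Spin}(7)$ acts on $G_\bO$ by isometric automorphisms, with $V$ the spin representation and $Z=\bR^7$. For a maximal torus, $V_\bC$ is the sum of eight lines $V_{\pm\pm\pm}$ with characters $\frac12(\pm\varepsilon_1\pm\varepsilon_2\pm\varepsilon_3)$, and $Z_\bC$ is the sum of seven lines with characters $0,\pm\varepsilon_1,\pm\varepsilon_2,\pm\varepsilon_3$. Put
$$\fk=V_{+++}\oplus V_{++-}\oplus V_{+-+}\oplus Z_{\varepsilon_1},\qquad\fh=\fk\oplus V_{+--},\qquad\fl=\fk\oplus Z_{\varepsilon_2}.$$
Characters add under the bracket, so these are subalgebras, of types $(5,6)$, $(4,6)$ and $(5,5)$. No two of the five lines $V_{+--}$, $V_{-\pm\pm}$ have characters adding up to $\varepsilon_1$ or $\varepsilon_2$. Hence in all three cases the sum of the remaining lines is a complementary subalgebra, and $\Omega_\fk,\Omega_\fh,\Omega_\fl$ are not $d_0$-exact. For $\fh$ we have $w=16$. Also $\fh\cap\fg=0$, since complex conjugation negates characters.
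\end{example}

\subsection{Mollification}
Let $U$ be open in a Carnot group $G'$, and let $f:U\to G$ be continuous. Fix a smooth probability density $\kappa$ supported in the unit ball of $G'$, and use the linear structure of $G$ to define
$$f_\epsilon(x)=\int f(x\cdot\delta_\epsilon y)\,\kappa(y)\,dy.$$
Near any compact subset of $U$ and for small $\epsilon>0$, this is smooth in $(x,\epsilon)$ and converges uniformly to $f$. Write $\rho_\epsilon=\osc_{2\epsilon}f$.

\begin{lemma}\label{lem:mollify}
Let $\vartheta$ be a left invariant $1$-form of weight $a$ on $G$, and let $Y$ be a left invariant vector field in the $b$-th layer of $G'$. Then
$$|\vartheta(Yf_\epsilon)|\leq C\epsilon^{-b}\rho_\epsilon^a,\qquad|\vartheta(\partial_\epsilon f_\epsilon)|\leq C\epsilon^{-1}\rho_\epsilon^a.$$
\end{lemma}
\begin{proof}
Fix $x$ and $\epsilon$. We may assume that $\rho=\rho_\epsilon(x)>0$. The map $\tilde f(y)=\delta_{1/\rho}(f(x)^{-1}f(x\cdot\delta_\epsilon y))$ sends the ball of radius $2$ into the unit ball. Hence $\tilde f_s(y)$ and its first derivatives at $(y,s)=(0,1)$ are bounded independently of $f$. Averaging commutes with affine maps, so $\tilde f_s(y)=\delta_{1/\rho}(f(x)^{-1}f_{s\epsilon}(x\cdot\delta_\epsilon y))$. Scaling back gives both estimates.
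\end{proof}

Let $\gamma$ be a smooth closed form on $G$ of pure weight $w$, and put $\beta_\epsilon=f_\epsilon^*\gamma$. By Cartan's formula,
$$\partial_\epsilon\beta_\epsilon=d\eta_\epsilon,\qquad\eta_\epsilon=\gamma(\partial_\epsilon f_\epsilon,df_\epsilon\,\cdot\,,\dots,df_\epsilon\,\cdot\,).$$
By Lemma \ref{lem:mollify}, the components of weight $v$ satisfy
\begin{equation}\label{eq:components}
|\beta_\epsilon^{[v]}|\leq C\,(|\gamma|\circ f_\epsilon)\,\epsilon^{-v}\rho_\epsilon^w,\qquad|\eta_\epsilon^{[v]}|\leq C\,(|\gamma|\circ f_\epsilon)\,\epsilon^{-v-1}\rho_\epsilon^w,
\end{equation}
with $C$ independent of $\gamma$.

\subsection{Testing against a Gaussian}
The next lemma extracts what we need from injectivity. It provides closed forms whose pullbacks are only polynomially small on a certain chain, while they are exponentially small near its boundary. Fix a subalgebra of type $(i,j)$ with $q\geq1$, and let $\zeta$ and $\Omega$ be as in Lemma \ref{lem:subalgebra}.

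\begin{lemma}\label{lem:gauss}
Suppose that $\dim G'=\dim G=n$, that $U\neq\varnothing$, and that $f$ is injective. There are entire functions $h_t$ for $t\geq1$, a smooth compactly supported $(n-q)$-form $\tau$ on $U$, a compact set $K\subset U$ containing $\supp d\tau$, and constants $c,C,\epsilon_0>0$, such that $\gamma_t=h_t(\zeta)\Omega$ satisfies:
\begin{enumerate}
\item $|\gamma_t|\circ f_\epsilon\leq Ce^{-ct}$ on $K$ for $0<\epsilon\leq\epsilon_0$;
\item $t^{q/2}\int f_{\epsilon_0}^*\gamma_t\wedge\tau$ has a nonzero limit as $t\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
The set $f(U)$ is open by invariance of domain. Pick $y_0\in f(U)$. Since $d\zeta$ is onto after complexification, there are real tangent vectors $v_1,\dots,v_q$ at $y_0$ whose images form a complex basis of $\bC^q$. Put $Y(s)=y_0+\sum s_kv_k$, and choose $A\in\mathrm{GL}_q(\bC)$ so that $\hat\zeta=A(\zeta-\zeta(y_0))$ satisfies $\hat\zeta(Y(s))=s+O(|s|^2)$. Let $B\subset\bR^q$ be a closed ball about $0$ whose radius $R$ is so small that $Y(B)\subset f(U)$ and $\operatorname{Re}\sum\hat\zeta_k(Y(s))^2\geq|s|^2/2$ on $B$. Define $h_t(\zeta)=\exp(-t\sum\hat\zeta_k^2)$. Rescaling $s$ by $t^{1/2}$ and using dominated convergence, we get
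\begin{equation}\label{eq:gauss}
t^{q/2}\int_BY^*\gamma_t\longrightarrow\pi^{q/2}/\det A.
\end{equation}

Let $c=R^2/4$. The open set $O=\{\operatorname{Re}\sum\hat\zeta_k^2>c\}$ contains $Y(\partial B)$, and $|h_t(\zeta)|\leq e^{-ct}$ on $O$. Choose a smooth map $\sigma:B\to U$ uniformly close to $f^{-1}\circ Y$, a smooth probability density $\mu$ on $G'$ supported close to the identity, and a small $\epsilon_0$. We can arrange that, for $g\in\supp\mu$, $\epsilon\leq\epsilon_0$ and $s\in\partial B$, the straight segment from $Y(s)$ to $f_\epsilon(g\sigma(s))$ lies in $O$. Define $\tau$ by requiring
$$\int\beta\wedge\tau=\int\mu(g)\Big(\int_B(g\sigma)^*\beta\Big)dg$$
for all $q$-forms $\beta$. It is smooth because $g\mapsto g\sigma(s)$ is a diffeomorphism for every $s$. By Stokes' theorem, $d\tau$ is supported in $K=(\supp\mu)\cdot\sigma(\partial B)$, where (1) holds. Stokes' theorem for the straight homotopy from $Y$ to $f_{\epsilon_0}\circ g\sigma$ gives
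$$\int_B(f_{\epsilon_0}\circ g\sigma)^*\gamma_t=\int_BY^*\gamma_t+O(e^{-ct}),$$
uniformly in $g\in\supp\mu$. Now (2) follows from \eqref{eq:gauss}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exponent}]
Take $G'=\bR^n$, where weight equals degree, and suppose that $w\alpha>q$. We have $\rho_\epsilon\leq C\epsilon^\alpha$. For fixed $t$, the estimate \eqref{eq:components} shows that $f_\epsilon^*\gamma_t\to0$ locally uniformly. Therefore
$$\Big|\int f_{\epsilon_0}^*\gamma_t\wedge\tau\Big|\leq\int_0^{\epsilon_0}\Big|\int\eta_s\wedge d\tau\Big|\,ds\leq Ce^{-ct}\int_0^{\epsilon_0}s^{w\alpha-q}\,ds,$$
where we used \eqref{eq:components} and Lemma \ref{lem:gauss}(1). This contradicts Lemma \ref{lem:gauss}(2). The two special cases follow from Examples \ref{ex:H} and \ref{ex:O}.
\end{proof}

\subsection{Pulling back closed forms}
From now on $G'=G$, and $G,f,\alpha,w$ are as in Theorem \ref{thm:main}. We use the subalgebra $\fh$ of Example \ref{ex:H} or \ref{ex:O}, so that $(i,j)$ is $(2r,3)$ or $(4,6)$. Put $p=w+1$, with dual exponent $p'=p/w$. On compact sets,
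\begin{equation}\label{eq:norm}
\|\rho_\epsilon^w\|_{L^{p'}}=\|\rho_\epsilon\|_{L^p}^w\leq C\epsilon^{w\alpha},\qquad\text{and}\qquad w\alpha>\frac{w^2}{w+1}>w-1.
\end{equation}

\begin{proposition}\label{prop:pullback}
Let $\gamma$ be a smooth closed form of bidegree $(i,j)$ on $G$, and let $\beta_\epsilon=f_\epsilon^*\gamma$.
\begin{enumerate}
\item The components of $\beta_\epsilon$ of weight less than $w$ tend to $0$ in $L^1_{\mathrm{loc}}$. Moreover,
$$\beta_\epsilon^{i,j}=P\beta_\epsilon^{i,j}+d_0a_\epsilon+c_\epsilon,$$
where $a_\epsilon$ is smooth and $c_\epsilon\to0$ as distributions.
\item The forms $P\beta_\epsilon^{i,j}$ converge to a distribution $\xi(\gamma)\in\mathcal D'(U;E^{i,j})$. For test functions $\varphi$ supported in a fixed compact set,
\begin{equation}\label{eq:rate}
|\langle P\beta_\epsilon^{i,j}-\xi(\gamma),\varphi\rangle|\leq C\epsilon^{w\alpha-w+1}\Big(\sum_k\|X_k\varphi\|_{L^p}+\epsilon\sum_a\|T_a\varphi\|_{L^p}\Big).
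\end{equation}
\item We have $D\xi(\gamma)=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
The first assertion follows from \eqref{eq:components} and \eqref{eq:norm}. Two components of the equation $d\beta_\epsilon=0$ read
\begin{align}
d_0\beta_\epsilon^{i,j}+d_H\beta_\epsilon^{i+1,j-1}+d_Z\beta_\epsilon^{i+2,j-2}&=0,\label{eq:closed1}\\
d_0\beta_\epsilon^{i-1,j+1}+d_H\beta_\epsilon^{i,j}+d_Z\beta_\epsilon^{i+1,j-1}&=0.\label{eq:closed2}
\end{align}
By \eqref{eq:closed1}, $d_0\beta_\epsilon^{i,j}\to0$ as distributions. The part $c_\epsilon$ of $\beta_\epsilon^{i,j}$ orthogonal to $\ker d_0$ is a fixed linear function of $d_0\beta_\epsilon^{i,j}$, so it also tends to $0$. This proves (1).

Since $Pd_0=0$, we have
$$\partial_sP\beta_s^{i,j}=Pd_H\eta_s^{i-1,j}+Pd_Z\eta_s^{i,j-1}.$$
The two components of $\eta_s$ on the right have weights $w-1$ and $w-2$. By \eqref{eq:components} and \eqref{eq:norm}, their local $L^{p'}$ norms are $O(s^{w\alpha-w})$ and $O(s^{w\alpha-w+1})$, and both bounds are integrable at $s=0$. Pairing with $\varphi$, integrating by parts, and integrating over $0<s\leq\epsilon$ gives (2).

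Finally, apply $P$ to \eqref{eq:closed2}, insert the decomposition in (1), and use $Pd_Hd_0=-Pd_0d_H=0$. In the limit we obtain (3).
\end{proof}

\subsection{Regularity of the pullback}
The following proposition is where the special algebra of the two families enters.

\begin{proposition}\label{prop:harmonic}
Every $\xi\in\mathcal D'(U;E^{i,j})$ with $D\xi=0$ satisfies $\sum_kX_k^2\xi=0$. In particular, $\xi$ is smooth.
\end{proposition}

The second statement follows from the first by H\"ormander's theorem \cite{Hormander}, as the $X_k$ generate $\fg$.

\begin{proof}[Proof for $G_r$]
No nonzero form containing all three $\theta^a$ is $d_0$-exact. Thus $E^{2r,3}$ consists of the forms $\nu\wedge\theta^1\wedge\theta^2\wedge\theta^3$ with $\nu$ in
$$W=\{\nu\in\Lambda^{2r}V_\bC^*\mid\omega_1\wedge\nu=\omega_2\wedge\nu=\omega_3\wedge\nu=0\}.$$
Since $d_H\xi$ is $d_0$-closed, the equation $D\xi=0$ says that $d_H\nu=0$.

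With respect to $J_1$, the forms $\omega_2\pm\sqrt{-1}\,\omega_3$ are nondegenerate forms of types $(2,0)$ and $(0,2)$, in some order, on a space of complex dimension $2r$. Multiplication by the $(2,0)$-form is injective on forms of type $(l,m)$ with $l<r$, and multiplication by the $(0,2)$-form is injective when $m<r$. So every element of $W$ has type $(r,r)$ for $J_1$, and by symmetry for $J_2$ and $J_3$. Hence the derivations of $\Lambda^*V_\bC^*$ induced by the $J_a$ annihilate $W$. Moreover, the elements of $W$ are primitive $(r,r)$-forms of middle degree, so by Weil's formula the Hodge star of $V$ acts on $W$ by a constant sign.

Let $\iota_k$ be contraction with $X_k$, and put $d_H^*=-\sum\iota_kX_k=\pm*d_H*$. It follows that $d_H^*\nu=0$. Using $\iota_ke^l+e^l\iota_k=\delta_{kl}$, we compute
$$0=-(d_Hd_H^*+d_H^*d_H)\nu=\sum_kX_k^2\nu+\sum_a\Big(\sum_{k,l}\omega_a(X_k,X_l)\,e^k\iota_l\Big)T_a\nu.$$
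Up to sign, the operator in parentheses is the derivation induced by $J_a$. It annihilates $T_a\nu$, which takes values in $W$.
\end{proof}

\begin{proof}[Proof for $G_\bO$]
We first identify the $\mathrm{Spin}(7)$-module $E=E^{4,6}$. The algebra $\fg_\bC$ is the nilradical of the parabolic subalgebra of $F_4$ with Levi factor $\mathfrak{so}_7\oplus\bC$. By Kostant's theorem \cite{Kostant}, the number of irreducible summands of $H^m(\fg_\bC)$ under the Levi factor is the number of minimal coset representatives of length $m$ for $W(F_4)/W(B_3)$. These Weyl groups have degrees $2,6,8,12$ and $2,4,6$, so this number is the coefficient of $t^m$ in
$$\frac{(1-t^8)(1-t^{12})}{(1-t)(1-t^4)}=(1+t^4)(1+t+\dots+t^{11}).$$
For $m=10$ it equals $2$. The classes of $\Omega_\fh$ and $\Omega_\fl$ are nonzero and have different bidegrees, so $E$ is irreducible. The subalgebra $\fh$ is stable under the standard Borel subalgebra of $\mathfrak{so}_7$, and its characters add up to $3\varepsilon_1$. Thus $P\Omega_\fh$ is a highest weight vector with character $3\varepsilon_1$, and $E$ is the module of trace-free tensors in $S^3\bC^7$.

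Write $D=\sum\sigma_kX_k$, where $\sigma_k=P(e^k\wedge\cdot\,):E\to E^{5,6}$. The $\sigma_k$ are not all zero, because $\Omega_\fk$ is not $d_0$-exact and is the product of $\Omega_\fh$ with an element of $V_\bC^*$. The formula $M(X_k\otimes X_l)=\sigma_k^*\sigma_l$ defines an equivariant map $M:V\otimes V\to\operatorname{End}E$. Recall that
$$S^2V\cong\bR\oplus\Lambda^3\bR^7,\qquad\Lambda^2V\cong\bR^7\oplus\Lambda^2\bR^7,$$
where the summand $\bR^7$ is spanned by the $\omega_a$.

For $m=1,3$ there is no nonzero $\mathrm{SO}(7)$-invariant linear form on $\Lambda^m\bC^7\otimes S^3\bC^7\otimes S^3\bC^7$. Indeed, an invariant multilinear form in an odd number of vectors is a sum of products of one determinant with inner products. At least four of the seven entries of the determinant come from the two symmetric factors, so two come from the same factor, and the term vanishes.

Therefore $M$ vanishes on $\Lambda^3\bR^7$ and on the $\omega_a$. The symmetric part of $M$ is then $\lambda\delta_{kl}$, where $\lambda=\frac18\sum\sigma_k^*\sigma_k$ is a positive scalar by Schur's lemma. We conclude that
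$$0=\sum_{k,l}\sigma_k^*\sigma_lX_kX_l\xi=\lambda\sum_kX_k^2\xi+\frac12\sum_a\Big(\sum_{k,l}\omega_a(X_k,X_l)\sigma_k^*\sigma_l\Big)T_a\xi=\lambda\sum_kX_k^2\xi.\qedhere$$
\end{proof}

\subsection{Recovering the map}
By Propositions \ref{prop:pullback} and \ref{prop:harmonic}, $\xi(h(\zeta)\Omega)$ is smooth for every entire $h$. Put $\xi=\xi(\Omega)$.

\begin{lemma}\label{lem:product}
For every entire $h$ we have $\xi(h(\zeta)\Omega)=h(\zeta\circ f)\,\xi$. Consequently $f$ is smooth on the open set where $\xi\neq0$.
\end{lemma}
\begin{proof}
Let $\beta_\epsilon=f_\epsilon^*\Omega$ and $u_\epsilon=h(\zeta\circ f_\epsilon)$, so that $\xi(h(\zeta)\Omega)=\lim u_\epsilon P\beta_\epsilon^{i,j}$. By Lemma \ref{lem:mollify}, locally $\|X_ku_\epsilon\|_{L^p}\leq C\epsilon^{\alpha-1}$ and $\|T_au_\epsilon\|_{L^p}\leq C\epsilon^{\alpha-2}$. Applying \eqref{eq:rate} to the test function $u_\epsilon\varphi$ gives
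$$|\langle u_\epsilon(P\beta_\epsilon^{i,j}-\xi),\varphi\rangle|\leq C_\varphi\,\epsilon^{(w+1)\alpha-w}\longrightarrow0.$$
Since $\xi$ is smooth, $u_\epsilon\xi\to h(\zeta\circ f)\xi$ locally uniformly. This proves the formula. Taking for $h$ the coordinate functions, we see that $\zeta\circ f$ is smooth where $\xi\neq0$. As $f$ is continuous and $\zeta$ is an immersion, $f$ is smooth there.
\end{proof}

\begin{lemma}\label{lem:nonzero}
The form $\xi$ does not vanish identically.
\end{lemma}
\begin{proof}
Take $\gamma_t,\tau,K$ from Lemma \ref{lem:gauss}. We claim that we may assume
\begin{equation}\label{eq:admissible}
\text{all components of $\tau$ have weight $\geq Q-w$, and those of $d\tau$ have weight $>Q-w$.}
\end{equation}
For $G_r$ this is automatic, since $\tau$ has degree $2r=Q-w$. For $G_\bO$ the form $\tau$ has degree $5$ and $Q-w=6$, so we must remove $\tau^{5,0}$ and $(d\tau)^{6,0}$. As $\omega_1$ is a symplectic form on $V=\bR^8$, every element of bidegree $(m,0)$ with $m\geq5$ is $d_0$-exact. Choose a linear right inverse $S$ of $d_0$ on these elements, with values in bidegree $(m-2,1)$, and replace $\tau$ by
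$$\tau-dS(\tau^{5,0})-S((d\tau)^{6,0}).$$
This form satisfies \eqref{eq:admissible}. The first correction is exact and the second is supported in $K$, so the conclusions of Lemma \ref{lem:gauss} still hold.

Suppose that $\xi=0$. Then $\xi(\gamma_t)=0$ for every $t$ by Lemma \ref{lem:product}. By \eqref{eq:admissible}, only the components of $f_\epsilon^*\gamma_t$ of weight at most $w$ contribute to $f_\epsilon^*\gamma_t\wedge\tau$. Also by \eqref{eq:admissible}, the component of $\tau$ of weight $Q-w$ is $d_0$-closed, so its product with any $d_0$-exact $q$-form is zero. Proposition \ref{prop:pullback}(1) and (2) now give $\int f_\epsilon^*\gamma_t\wedge\tau\to0$ as $\epsilon\to0$.

Finally, only the components of $\eta_s$ of weight at most $w-1$ contribute to $\eta_s\wedge d\tau$. By \eqref{eq:components}, \eqref{eq:norm} and Lemma \ref{lem:gauss}(1),
$$\Big|\int f_{\epsilon_0}^*\gamma_t\wedge\tau\Big|\leq\int_0^{\epsilon_0}\Big|\int\eta_s\wedge d\tau\Big|\,ds\leq Ce^{-ct}\int_0^{\epsilon_0}s^{w\alpha-w}\,ds=O(e^{-ct}).$$
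This contradicts Lemma \ref{lem:gauss}(2).
\end{proof}

It remains to use the classical description of the smooth solutions. It follows from \cite{Yamaguchi}, or from \cite{CO} together with the fact \cite{Pansu} that the graded automorphisms of these groups are similarities.

\begin{theorem}[\cite{Pansu,Yamaguchi,CO}]\label{thm:smooth}
A smooth diffeomorphism between connected open subsets of $G_r$ or $G_\bO$ which preserves the horizontal distribution is the restriction of a M\"obius transformation.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $U_0\subseteq U$ be the set of points near which $f$ is smooth with invertible differential. By Lemmas \ref{lem:product} and \ref{lem:nonzero}, $f$ is smooth on some nonempty open set. The image of that set is open, so $U_0\neq\varnothing$ by Sard's theorem. On $U_0$ the map $f$ preserves the horizontal distribution, since otherwise $\osc_\epsilon f\geq c\epsilon^{1/2}$ on an open set, whereas $\alpha>1/2$. Let $U_1$ be a component of $U_0$. By Theorem \ref{thm:smooth}, $f$ agrees on $U_1$ with a M\"obius transformation $g$.

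We show that $U_1$ is closed in $U$. Let $x\in U\cap\overline{U_1}$. Then $g(x)=f(x)\in G$, so $g$ is a smooth map into $G$ near $x$. On $U_1$ we have $f_\epsilon\to g$ locally in $C^1$, hence $\xi=P(g^*\Omega)^{i,j}$. By continuity this also holds at $x$. The form $(g^*\Omega)^{i,j}(x)$ is a nonzero multiple of the pullback of $\Omega_\fh$ by the graded automorphism of $\fg$ induced by $dg_x$. It is therefore $d_0$-closed and not $d_0$-exact, and so $\xi(x)\neq0$. By Lemma \ref{lem:product}, $f$ is smooth near $x$, and by continuity $df_x=dg_x$ is invertible. Thus $x\in U_0$, and hence $x\in U_1$. Since $U$ is connected, $U_1=U$.
\end{proof}

\appendix
\section{The Case of Sublinear Bilipschitz Equivalences}

We deduce Corollary \ref{cor:sbe} from Theorem \ref{thm:main}. Normalize the curvature of $X$ to lie in $[-4,-1]$, and let $(\cdot|\cdot)$ be the Gromov product at $o$. We use the following known facts.
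\begin{itemize}
\item The function $\varrho(a,b)=e^{-(a|b)}$ is a metric on $\partial X$ \cite{Bourdon}. On $G=\partial X\setminus\{\infty\}$ it is locally bilipschitz to the Carnot--Carath\'eodory metric. A ball of radius $R$ in $X$ is covered by $Ce^{QR}$ unit balls.
\item An $(L,A)$-quasigeodesic segment in $X$ stays within $C_L(A+1)$ of the geodesic joining its endpoints \cite{GS}.
\item Sublinear bilipschitz equivalences, taken up to sublinear distance, form a group. This group acts on $\partial X$ by homeomorphisms, which are obtained as limits along geodesic rays \cite{Cornulier}.
\end{itemize}
Let $F$ be as in Definition \ref{def:sbe}, with boundary map $f$. Let $c_a$ be the unit speed ray from $o$ to $a\in\partial X$, and put $y_t(a)=F(c_a(t))$. For $y\neq o$ let $\hat y$ be the endpoint of the ray from $o$ through $y$, so that $\varrho(\hat y,\hat y')\leq e^{-(y|y')}$. All error terms below are uniform in the boundary points. The next lemma is in the spirit of Pallier's boundary estimates \cite{Pallier}.

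\begin{lemma}\label{lem:shadow}
We have $\varrho(\hat y_t(a),f(a))\leq e^{-|y_t(a)|+o(t)}$. For fixed $C$, if $\varrho(a,b)\leq Ce^{-t}$, then $\varrho(f(a),f(b))\leq e^{-|y_t(a)|+o(t)}$.
\end{lemma}
\begin{proof}
Write $y_t=y_t(a)$, so that $t/L-o(t)\leq|y_t|\leq Lt+o(t)$. Let $T=L^2t$. On $[0,T]$ the path $s\mapsto y_s$ is an $(L,u(T))$-quasigeodesic. So $y_t$ lies within $o(t)$ of the segment $[o,y_T]$, and $(y_t|y_T)\geq|y_t|-o(t)$. For $s\geq T$ we have $(y_s|y_{s+1})\geq s/L-o(s)$. Summing over $s=T,T+1,\dots$ gives $\varrho(\hat y_T,f(a))\leq e^{-Lt+o(t)}$, and the first estimate follows.

If $\varrho(a,b)\leq Ce^{-t}$, then $d(c_a(t),c_b(t))$ is bounded, so $d(y_t(a),y_t(b))=o(t)$. The second estimate now follows from the first, applied to $a$ and to $b$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sbe}]
After composing with an isometry we may assume that $f$ fixes $\infty$, so that it restricts to a homeomorphism of $G$. Let $N_t$ be a maximal $e^{-t}$-separated subset of $\partial X$. A unit ball of $X$ contains boundedly many of the points $c_a(t)$, $a\in N_t$. Those among these points whose images lie in a given unit ball form a set of diameter $o(t)$, so there are at most $e^{o(t)}$ of them. The shell $\{k\leq|y|<k+1\}$ is covered by $Ce^{Qk}$ unit balls, and only $O(t)$ shells contain points $y_t(a)$. Hence
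$$\sum_{a\in N_t}e^{-Q|y_t(a)|}\leq e^{o(t)}.$$
Balls of radius $\epsilon$ in $G$ have measure $C\epsilon^Q$. By Lemma \ref{lem:shadow}, for compact $K\subset G$,
$$\int_K(\osc_{e^{-t}}f)^Q\leq e^{-Qt+o(t)}.$$
Thus $f$ is $\alpha$-H\"older in $L^Q$ for every $\alpha<1$. Since $Q=4r+6\geq2r+7$ for $G_r$ and $Q=22\geq17$ for $G_\bO$, Theorem \ref{thm:main} shows that $f$ is M\"obius.

Composing with a further isometry, we may assume that $f$ is the identity. The first estimate of Lemma \ref{lem:shadow} then gives $d(y_t(a),c_a(|y_t(a)|))=o(t)$. The second, with $\varrho(a,b)=e^{-t}$, gives $|y_t(a)|\leq t+o(t)$. The same inequality for an inverse of $F$ gives $t\leq|y_t(a)|+o(t)$. Therefore $d(F(c_a(t)),c_a(t))=o(t)$, uniformly in $a$.
\end{proof}

\end{document}
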